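\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\rc}{{\rm rc}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\red}{{\rm red}}
\newcommand{\sing}{{\rm sing}}
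\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title[0-cycles and ring class fields]{0-cycles and ring class fields of
arbitrarily singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a reciprocity isomorphism for the Levine--Weibel Chow group of
0-cycles with no hypothesis on the singularities. Let $X$ be a reduced
equidimensional quasi-projective scheme, defined over a finite field or flat
over $\Z$. We show that $\CH_0(X)$ is finitely generated, and that its
profinite completion is the Galois group of an abelian cover of $X_\reg$
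specified by local conditions at infinity and at the singular points of
codimension one. As an application, every finite abelian cover of a smooth
quasi-projective variety over a finite field, however wildly ramified, is
described by the Chow group of a compactification.
\end{abstract}

\maketitle

\section{Introduction}
Let $U$ be a regular scheme of finite type over $\Z$ and let $\sZ_0(U)$ be the
free abelian group on its closed points. Frobenius elements define a
homomorphism
\[
\theta\colon \sZ_0(U)\to\pi_1^\ab(U)
\]
with dense image. (If $U$ is disconnected, the target is the product over its
components.) Class field theory asks for the relations among these elements.
When $U$ is smooth and projective over a finite field, Kato and Saito
\cite{KS1} showed that the relations are exactly the rational equivalences.

Krishna \cite{Kr} extended this to certain singular schemes $X$, using the Chow
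group $\CH_0(X)$ of Levine and Weibel \cite{LW}, which is a quotient of
$\sZ_0(X_\reg)$. Ghosh and Krishna \cite{GK} enlarged the class of allowed
singularities. Write $A_0(X)$ and $\pi_1^\ab(X_\reg)^0$ for the degree zero
parts.

\begin{thm}[{\cite[Theorem~1.2]{Kr}, \cite[Theorem~1.2]{GK}}]\label{thm:old}
Let $X$ be an integral projective scheme over a finite field, regular in
codimension one. Then $\theta$ factors through $\CH_0(X)$. The map
$A_0(X)\to\pi_1^\ab(X_\reg)^0$ is an isomorphism of finite groups if the
singularities of $X$ are isolated, or if $X$ satisfies $R_3$ and $S_4$.
\end{thm}

Regularity in codimension one cannot simply be deleted here, as the cuspidal
cubic in \cite[\S 2]{Kr} shows. Number theory suggests what should be true
instead. The Picard group of a non-maximal order $\sO$ is the Galois group of
its ring class field, whose ramification is controlled by the unit groups of
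the local rings of $\sO$. We prove the corresponding statement in every
dimension.

\subsection{Main results}
By an \emph{arithmetic variety} we mean a reduced quasi-projective scheme $X$
over $\Z$, of pure Krull dimension $d\ge2$, which is either flat over $\Z$ or
defined over some $\F_p$. It may be reducible, and its singularities are
arbitrary.

Let $\xi\in X$ be a point of codimension one. A \emph{flag through $\xi$} is a
sequence of points $P=(x_0,\dots,x_{d-1}=\xi)$, each a specialization of the
next, with $\dim\ov{\{x_i\}}=i$. Given $\chi\in H^1(X_\reg,\Q/\Z)$ and
$u_1,\dots,u_d\in\sO_{X,\xi}^\times$, Kato's residue maps (see
\S\ref{sec:Kato}) define the higher local symbol
\begin{equation}\label{eqn:symbol}
\chi_P\{u_1,\dots,u_d\}=
\partial_{x_0}\cdots\partial_{x_{d-1}}\bigl(\chi\cup\{u_1,\dots,u_d\}\bigr)
\in H^1(k(x_0),\Q/\Z)=\Q/\Z.
\end{equation}
We call $\chi$ \emph{admissible at $\xi$} if these symbols vanish for all such
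$P$ and $u_i$. We shall see that this depends only on $\chi$ and the
one-dimensional ring $\sO_{X,\xi}$. If the order of $\chi$ is invertible in
$k(\xi)$, it says that the residues of $\chi$ along the branches at $\xi$ add
up to zero (Theorem~\ref{thm:purity}).

\begin{defn}\label{defn:rc}
We call $\chi\in H^1(X_\reg,\Q/\Z)$ a \emph{ring class character} of $X$ if
the following hold.
\begin{enumerate}
\item $\chi$ is admissible at each of the finitely many singular points of
codimension one in $X$.
\item $\chi$ \emph{splits at infinity}: for every integral curve
$C\subset X_\reg$, it is trivial on the decomposition group of each place of
the global field $k(C)$ which has no center on $X$.
\end{enumerate}
We let $\pi_1^\rc(X)$ be the quotient of $\pi_1^\ab(X_\reg)$ dual to the group
of these characters.
\end{defn}

If $X$ is projective, (2) only says that $\chi$ is trivial at the real points
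of $X_\reg$. So it is vacuous for projective schemes over a finite field.

\begin{thm}\label{thm:main}
Let $X$ be an arithmetic variety.
\begin{enumerate}
\item The group $\CH_0(X)$ is finitely generated, and $\theta$ induces an
injective reciprocity map
\[
\theta_X\colon\CH_0(X)\to\pi_1^\rc(X)
\]
which identifies $\pi_1^\rc(X)$ with the profinite completion of $\CH_0(X)$.
\item If $X$ is projective over a finite field, then $\theta_X$ restricts to
an isomorphism of finite groups $A_0(X)\xrightarrow{\simeq}\pi_1^\rc(X)^0$.
Here degree zero means degree zero on each irreducible component.
\item If no irreducible component of $X$ is proper over a finite field (for
example, if $X$ is flat over $\Z$), then $\theta_X$ is an isomorphism of
finite groups.
\end{enumerate}
\end{thm}

If $X$ is projective over a finite field and regular in codimension one, both
conditions of Definition~\ref{defn:rc} are empty, so
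$\pi_1^\rc(X)=\pi_1^\ab(X_\reg)$. Thus Theorem~\ref{thm:main} contains
Theorem~\ref{thm:old}. Its main content is the case of singularities in
codimension one. The closest earlier result in that case is Bloch's formula
for singular surfaces over a field \cite{BKS}, which links a modified Chow
group of such a surface to the id\`ele class groups of \cite{KS2}.
Quasi-projectivity cannot be replaced by properness
(Example~\ref{exm:proper}).

The theorem shows that the Chow group does not see singularities of higher
codimension.

\begin{cor}\label{cor:codim}
If two projective arithmetic varieties become isomorphic after removing closed
subsets of codimension at least two, then their Chow groups of 0-cycles are
isomorphic.
\end{cor}

\subsection{Abelian covers of open varieties}
The introduction of \cite{GK} raises the question whether the wildly ramified
abelian covers of a smooth variety can be described by the Chow group of
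0-cycles of a compactification. The answer is yes, if the compactification is
allowed to be singular and to depend on the cover.

\begin{thm}\label{thm:compact}
Let $U$ be a regular connected arithmetic variety. Let $U'\to U$ be a connected
finite abelian \'etale cover in which all real points split. Then there is an
integral projective scheme $X$ with $X_\reg=U$ such that the Artin map
$\sZ_0(U)\to\Gal(U'/U)$ factors through $\CH_0(X)$.

Consequently, the quotient of $\pi_1^\ab(U)$ by the complex conjugations at
real points is $\varprojlim_X\wh{\CH_0(X)}$. Here $X$ runs through these
compactifications, ordered by inclusion of their groups of rational
equivalences.
\end{thm}

For curves over a finite field this is the theory of Rosenlicht and Lang
\cite{Serre}. For number rings it is false, as one sees from $\Z[1/5]$ and
$\Q(\sqrt5)$. So the assumption $d\ge2$ is needed over $\Z$.

\subsection{Outline}
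In \S\ref{sec:moving} we prove moving lemmas which show that $\CH_0(X)$
satisfies ray class relations on every curve. Over infinite fields, moving
lemmas of this kind go back to Levine \cite{Lev}. In characteristic $p$ we
replace generic choices by the device of adding $p$-th powers, due to Gabber
\cite{Gab} and Poonen \cite{Poo}, and by the distribution of points in ray
classes. The existence theorems of Wiesend and of Kerz--Saito then show that
every character of $\CH_0(X)$ is a Galois character.

In \S\ref{sec:local} we determine which Galois characters occur. The key step
attaches a differential form to a character and a singular local ring. It is
modelled on Kato's refined Swan conductor \cite{Kato2} and its use in
\cite{KeS}. Since our ring is not a valuation ring, we obtain the form from
Serre duality on the singular divisor. The main theorems are proved in
\S\ref{sec:CFT} and \S\ref{sec:compact}.

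\section{Moving 0-cycles on singular schemes}\label{sec:moving}
In this section and the next two, $X$ is an arithmetic variety, $Y\subset X$ is
a nowhere dense reduced closed subscheme containing $X_\sing$, and
$U=X\setminus Y$. We fix a reduced projective scheme $\ov X$ containing $X$ as
a dense open subscheme.

\subsection{The Chow group}
A \emph{parameter curve} is a closed subscheme $C\subset X$ of pure dimension
one such that $C\cap Y$ is finite and the ideal of $C$ is generated by $d-1$
elements at each point of $C\cap Y$. It is a \emph{Cartier curve} if it is
reduced and these elements form a regular sequence. Let $\sO_{C,Y}^\times$ be
the group of units defined on some dense open subset of $C$ containing
$C\cap Y$. For $f$ in this group, put
$\dv_C(f)=\sum m_i\dv_{C_i}(f)\in\sZ_0(U)$, where the $C_i$ are the reduced
irreducible components of $C$ and the $m_i$ are their multiplicities.

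Let $\sR_0(X,Y)$ be the subgroup generated by these cycles for Cartier curves
$C$, and set
\[
\CH_0(X,Y)=\sZ_0(U)/\sR_0(X,Y),\qquad \CH_0(X)=\CH_0(X,X_\sing).
\]
This is the definition used in \cite{Kr} and \cite{GK}. Note that
$\sR_0(X,Y')\subset\sR_0(X,Y)$ when $Y\subset Y'$.

\begin{exm}\label{exm:proper}
We use a classical type of non-projective surface. Take a line and a smooth
conic in $\P^2_{\F_p}$ which meet in two rational points, and identify them by
an isomorphism fixing these points. The result is a proper integral scheme $S$
\cite[Th\'eor\`eme~5.4]{Fer}. If a line bundle on $S$ pulls back to $\sO(a)$,
its degrees on the line and the conic give $a=2a$, so $a=0$. A Cartier curve
on $S$ would be a Cartier divisor with $a>0$. Hence there is none, and
$\CH_0(S)=\sZ_0(S_\reg)$ is not finitely generated.
\end{exm}

\subsection{Complete intersections}
Fix an ample line bundle $L$ on $\ov X$. In characteristic $p$, take
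$L=L_0^{\otimes p}$. A \emph{form} is a section of a power of $L$, and $V(-)$
denotes a zero scheme in $\ov X$. By Serre vanishing, a form of large degree
can be prescribed on a given closed subscheme and made nonzero at finitely many
given points outside it. For a non-closed point, one does this by prescribing
the value at a closed specialization. We use this without comment.

Call a tuple of forms \emph{proper} if each subtuple $g_I$ satisfies
\begin{equation}\label{eqn:proper}
\dim V(g_I)\le d-|I|,\qquad \dim(V(g_I)\cap Y)\le d-1-|I|.
\end{equation}
Negative dimension means empty. For a proper $d$-tuple, let $[g_1,\dots,g_d]$
be the 0-cycle of the finite scheme $V(g_1,\dots,g_d)\cap U$. As $U$ is
regular, it takes products to sums in each entry.

\begin{lem}\label{lem:ci}
\begin{enumerate}
\item Let $C\subset X$ be a closed subscheme of pure dimension one with
$C\cap Y$ finite. Let $T\subset C$ be a finite set of closed points at which
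its ideal has $d-1$ generators. Then there is a proper tuple
$g=(g_1,\dots,g_{d-1})$ such that $V(g)$ contains $C$ and equals $C$ near $T$.
\item Let $C$ be a parameter curve and $f\in\sO^\times_{C,Y}$. There are proper
$d$-tuples $(g,s)$ and $(g,s')$, with $\deg s=\deg s'$, such that $\dv_C(f)$
and $[g,s]-[g,s']$ differ by divisors of functions on integral curves disjoint
from $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose the $g_i$ successively in the ideal $\sI$ of the schematic closure
of $C$, with classes generating $\sI/\fm_x\sI$ for $x\in T$. To get
\eqref{eqn:proper}, we need $g_i$ to be nonzero at the generic points of
finitely many subschemes which have dimension at least two, or lie in $Y$ and
have positive dimension. These points are not in the closure of $C$.

(2) Apply (1) with $T=C\cap Y$. Keep $f$ on the components of $C$ which meet
$Y$, and put $f=1$ on all other components of $V(g)$. The two kinds of
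components do not meet on $Y$. So $f$ is a unit on a dense open subset
$C^\circ\subset V(g)$ containing $V(g)\cap Y$.

Let $\Xi$ be the set of generic points of all the $V(g_I)$ and $V(g_I)\cap Y$.
Choose $s'$ vanishing on the finite set $V(g)\setminus C^\circ$ and at no point
of $\Xi$. After replacing $s'$ by a large power, $fs'$ extends to $V(g)$ and
lifts to a form $s$ which vanishes at no point of $\Xi$. Since $V(g)\cap U$ is
Cohen--Macaulay, the divisor of $s/s'$ on it is $[g,s]-[g,s']$.
\end{proof}

Put $b=ss'$ and $\alpha(g)=[g,s]-[g,s']$. This cycle makes sense whenever $g$
is \emph{$b$-proper}, meaning that \eqref{eqn:proper} holds for the subtuples
of $(g,b)$ which contain $b$. It depends only on the $g_i$ modulo $b$. Suppose
that a form $h$ vanishes at no generic point of any $V(b,g_I)$ or
$V(b,g_I)\cap Y$, and that
\begin{equation}\label{eqn:move}
g_i^+\equiv g_ih,\qquad g_i^-\equiv h\pmod b.
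\end{equation}
Then the two tuples obtained by substituting $g_i^\pm$ for $g_i$ are
$b$-proper, and $\alpha(g)$ is the difference of their cycles. We call this
\emph{moving $g_i$}. The next lemma is our substitute for Bertini's theorem.

\begin{lem}\label{lem:cut}
Let $S\subset\ov X$ be a generically reduced closed subscheme of pure dimension
$m\ge2$. Let $\phi$ be a morphism from $S$ to a scheme of finite type over
$\Z$ which contracts no irreducible component to a point. If $X$ is flat over
$\Z$, assume that $\phi$ is the map to $\Spec\Z$. Let $b,g$ be forms of
positive degree with
\[
\dim(S\cap V(b))\le m-1,\qquad\dim(S\cap V(b,g))\le m-2,
\]
and let $\Xi\subset\ov X$ be a finite set. Then there are forms $h$,
$g^+\equiv gh$ and $g^-\equiv h \pmod b$ such that:
\begin{enumerate}
\item $h$ vanishes at no point of $\Xi$, and $g^\pm$ at no point of
$\Xi\setminus V(b)$;
\item $S\cap V(g^\pm)$ is generically reduced of pure dimension $m-1$, and
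$\phi$ contracts none of its components.
\end{enumerate}
\end{lem}
\begin{proof}
Add the generic points of $S$ and of $S\cap V(b)$ to $\Xi$. Choose a form $c$
of positive degree vanishing at no point of $\Xi$. We shall take $h$ to be a
power of $c$. Then $S\cap V(b,g^\pm)$ lies in $\Sigma=S\cap V(b,gc)$, which has
dimension at most $m-2$. So no component of $S\cap V(g^\pm)$ lies in $V(b)$.
Hence, to keep these components out of a nowhere dense closed set
$A\subset S$, it is enough to make $g^\pm$ nonzero at finitely many suitable
closed points outside $V(b)$. The same is true of condition (1).

A contracted component would be projective over a finite field, of dimension
$m-1\ge1$. It would meet $V(b)$ in dimension $m-2$, and so contain a component
of $\Sigma$. It would therefore lie in one of finitely many fibers of $\phi$
determined by $\Sigma$. Let $A$ be the union of these fibers and $S_\sing$. It
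is nowhere dense. Below, $G$ stands for $g$ or $1$, according to the sign.

Suppose that $X$ is flat over $\Z$. We take $g^\pm=Gc^N+ab$ with $N$ large. The
forms $a$ which satisfy the non-vanishing conditions for $\Xi$ and $A$ contain
a coset of a subgroup of finite index. So they are Zariski dense in the space
of forms over $\Q$. By Bertini's theorem in characteristic zero, we can choose
$a$ among them so that $g^\pm$ has smooth zero locus on
$(S\setminus(A\cup V(b)))_\Q$. This gives (2).

Suppose that $X$ is over $\F_p$. As $L$ is a $p$-th power, the differential of
a form is well defined. Choose $G'=Gc^{N_0}+a_0b$ whose differential on $S$ is
nonzero at one smooth closed point of each component, outside $V(b)$. Enlarge
$A$ by $S\cap V(c)$ and the zero locus of $dG'$. Now take
\[
g^\pm=G'c^{pN}+(ab)^p,
\]
where $a$ is a section of the appropriate power of $L_0$. For large $N$ we can
choose $a$ to satisfy the non-vanishing conditions for $\Xi$ and $A$. Since
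$dg^\pm=c^{pN}dG'$, the zero locus is smooth outside $A$. This gives (2).
\end{proof}

\begin{prop}\label{prop:move}
If $C$ is a parameter curve and $f\in\sO^\times_{C,Y}$, then
$\dv_C(f)\in\sR_0(X,Y)$.
\end{prop}
\begin{proof}
Integral curves disjoint from $Y$ are Cartier. By Lemma~\ref{lem:ci}, it is
enough to treat $\alpha(g)$ for a $b$-proper tuple $g$. Let $Z\subset Y$ be the
locus where $X$ is not Cohen--Macaulay. Since $X$ is reduced, $\dim Z\le d-2$.
Put $W_i=V(g_1,\dots,g_i)$. We arrange by induction on $i\le d-1$ that $W_i$ is
generically reduced of pure dimension $d-i$, has no vertical component if $X$
is flat over $\Z$, and satisfies
\[
\dim(W_i\cap Y)\le d-1-i,\qquad\dim(W_i\cap Z)\le d-2-i.
\]
This holds for $i=0$. To pass from $i$ to $i+1$, move $g_{i+1}$ by
Lemma~\ref{lem:cut} with $S=W_i$ (and $\phi$ the identity in characteristic
$p$). Include in $\Xi$ the points needed for \eqref{eqn:move} and the generic
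points of $W_i\cap Y$ and $W_i\cap Z$. The new dimension bounds hold outside
$V(b)$ by part (1) of that lemma, and on $V(b)$ by $b$-properness.

At the end, $W_{d-1}\cap X$ misses $Z$. So it is cut out by a regular sequence
and is Cohen--Macaulay. Being generically reduced, it is reduced. It is
therefore a Cartier curve, and $\alpha(g)$ is the divisor of $s/s'$ on it.
\end{proof}

\begin{cor}\label{cor:ray}
Let $C\subset X$ be an integral curve not contained in $Y$, with normalization
$\wt C$. There is an effective divisor $\ff$ on $\wt C$, supported over $Y$,
such that $\dv_C(f)\in\sR_0(X,Y)$ whenever $f\in k(C)^\times$ and
$f\equiv1\pmod\ff$. Moreover, the closed points of any dense open subset
$U'\subset U$ generate $\CH_0(X,Y)$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:ci}(1) at a regular point of $C\cap U$. It makes $C$ a
component of multiplicity one of a parameter curve $C'$. Extend $f$ by $1$ on
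the other components. If $\ff$ is larger than the conductor of $C'_\red$ at
each point over $Y$, this is a unit of $C'_\red$ along $Y$. Lift it to
$\sO^\times_{C',Y}$ and apply Proposition~\ref{prop:move}.

Given a closed point $x\in U$, choose $C$ regular at $x$ and meeting $U'$.
Choose $f\equiv1\pmod\ff$ with a simple zero at $x$ and invertible at the other
points of $\wt C$ over $X\setminus U'$. Then $[x]-\dv_C(f)$ is supported on
$U'$.
\end{proof}

\subsection{A uniform modulus in characteristic $p$}
Over a finite field we need to bound $\ff$ uniformly. For this we use curves in
$\P^M_X$.

\begin{prop}\label{prop:push}
Let $X$ be projective over $\F_p$ and let $Y$ have pure dimension $d-1$. Let
$q\colon\P^M_X\to X$ be the projection. If $C$ is a parameter curve for
$(\P^M_X,\P^M_Y)$ and $f\in\sO^\times_{C,\P^M_Y}$, then
$q_*\dv_C(f)\in\sR_0(X,Y)$.
\end{prop}
\begin{proof}
For integral curves disjoint from $\P^M_Y$, this follows by taking norms. So it
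is enough to treat $\alpha(g)$ for a $b$-proper tuple $g=(g_1,\dots,g_{e-1})$
on $\P^M_X$, where $e=d+M$. Move $g_1,\dots,g_{e-2}$ by Lemma~\ref{lem:cut},
starting with $S=\P^M_Y$ and using $\phi=q$. We may then assume that
$E=\P^M_Y\cap V(g_1,\dots,g_{e-2})$ is a generically reduced curve, finite over
$X$.

We claim that $g_{e-1}$ can be moved so that $E\cap V(g_{e-1})$ is reduced and
embeds in $X$. Take $h=c^N$, with $c$ nonzero at the points needed for
\eqref{eqn:move}, and let $G$ be $g_{e-1}$ or $1$. Let $\wt E$ be the
normalization of $E_\red$. Choose an effective divisor $\ff$ on $\wt E$ which
meets every component, contains all points over $E_\sing$, and is so large that
$\sO_{\wt E}(-\ff)$ lies in the ideal of $V(b)$ in $\sO_{E_\red}$. The form
$Gc^N$ has no zero on $E\cap V(b)$. So for large $N$ there is
$G'=Gc^N+a_0b$ with no zero on $\ff$.

On each component of $\wt E$, the divisor of $G'$ defines a ray class modulo
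$\ff$, whose degree $r$ over $\F_p$ grows with $N$. By the Chebotarev theorem
for ray classes, this class contains at least $\epsilon p^r/r$ closed points,
with $\epsilon>0$ independent of $N$. Only $O(p^{r/2})$ closed points $x$ of
degree $r$ have $k(x)\ne k(q(x))$. We can thus choose one point in each of
these classes so that all have $k(x)=k(q(x))$ and their images in $X$ are
distinct. Their sum is the divisor of a section $\sigma\equiv G'\pmod\ff$ on
$\wt E$. We have $\sigma=G'+ab$ for a section $a$ on $E_\red$, which lifts to a
form when $N$ is large. Taking $g_{e-1}^\pm=G'+ab$ proves the claim.

Now $C'=V(g)$ is a curve, because it meets the ample divisor $V(b)$ in a finite
set. Its fiber over $y\in Y$ is empty or equal to $\Spec k(y)$. By properness
and Nakayama's lemma, $C'\to X$ is a closed immersion over a neighborhood of
$Y$.

Let $x\in C'$ lie over $y\in Y$, and let $t_1,\dots,t_M$ be affine coordinates
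on $\P^M$ near $x$. Choose $\tau_j\in\sO_{X,y}$ such that $t_j-\tau_j$ vanishes
on $C'$. These $M$ elements are independent in $\fm_x/\fm_x^2$, so they belong
to a minimal system of generators of the ideal of $C'$. Thus the image of $C'$
is defined at $y$ by $e-1-M=d-1$ equations. Up to contributions of curves
disjoint from $Y$, the cycle $q_*\alpha(g)$ is therefore the divisor of $s/s'$
on a parameter curve in $X$. We conclude by Proposition~\ref{prop:move}.
\end{proof}

\begin{cor}\label{cor:modulus}
Let $X$ be projective over $\F_p$. There is an effective Cartier divisor $D$
with $Y\subset|D|$ and with the following property. If $C\not\subset|D|$ is an
integral curve with normalization $\nu\colon\wt C\to X$, and
$f\equiv1\pmod{\nu^*D}$, then $\dv_C(f)\in\sR_0(X,Y)$.
\end{cor}
\begin{proof}
Choose a finite morphism $\pi\colon X\to\P^d$ which is \'etale over a dense
open set (see \cite[Theorem~1]{Ked}). Choose an effective divisor
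$\Delta\subset\P^d$ containing $\pi(Y)$, outside which $\pi$ is \'etale. Over
$\P^d\setminus\Delta$ the diagonal of $X\times_{\P^d}X$ is open and closed. Let
$\varepsilon$ be its characteristic function. After replacing $\Delta$ by a
multiple, $\delta\varepsilon$ extends over $\Delta$ for every local equation
$\delta$ of $\Delta$. Put $D=2\pi^*\Delta$.

Embed $\wt C$ in some $\P^M$. Then $C'=X\times_{\P^d}\wt C\subset\P^M_X$ is the
inverse image of a regular curve in $\P^d\times\P^M$ under the finite map
$\pi\times1$. So it is a parameter curve for $(\P^M_X,\P^M_{|D|})$. The
function $1+(f-1)\varepsilon$ on $C'$ extends to a unit at the points over
$\Delta$, because $\delta^2$ divides $f-1$ there. It equals $f$ on the graph of
$\nu$, which has multiplicity one, and $1$ on the other components. Now apply
Proposition~\ref{prop:push} to $(X,|D|)$.
\end{proof}

\section{Local symbols along the singular locus}\label{sec:local}
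In this section we show that a character is admissible exactly when it kills
the local units of parameter curves. We put $n=d-1$ and fix
$\chi\in H^1(U,\Z/m)$, viewing $\Z/m$ as a subgroup of $\Q/\Z$.

\subsection{Kato's complex}\label{sec:Kato}
For a scheme $S$ of finite type over $\Z$, Kato \cite[\S1]{Kato1} defines a
complex whose term in degree $j$ is
\[
\bigoplus_{\dim\ov{\{x\}}=j}H^{j+1}(k(x),\Z/m(j));
\]
see also \cite{JSS}. In characteristic $p$, the $p$-primary part of the
coefficients is given by logarithmic de Rham--Witt sheaves. We write
$\partial_y$ for the component of the differential at $y$. On the summand of
$x$, it is $\sum_v\Cor_{k(v)/k(y)}\partial_v$. Here $v$ runs through the
\emph{branches} at $y$, that is, the points above $y$ in the normalization of
$\ov{\{x\}}$, and the residue $\partial_v$ factors through the henselization at
$v$. We use the following standard properties. The signs depend only on the
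degrees.
\begin{enumerate}
\item[(K1)] We have $\partial\partial=0$. Corestriction along a finite morphism
commutes with $\partial$ and satisfies the projection formula.
\item[(K2)] If $y\in U$, and $u_2,\dots,u_j$ are units of $\ov{\{x\}}$ at $y$,
then
\[
\partial_y(\chi|_x\cup\{g,u_2,\dots,u_j\})
=\pm\ord_y(g)\,\chi|_y\cup\{\bar u_2,\dots,\bar u_j\}.
\]
\item[(K3)] If $m$ is invertible in $k(v)$ and the $u_i$ are units at $v$, then
$\partial_v(\chi\cup\{u_1,\dots,u_j\})
=\pm\partial_v(\chi)\cup\{\bar u_1,\dots,\bar u_j\}$, where
$\partial_v(\chi)\in H^0(k(v),\Z/m(-1))$.
\item[(K4)] There is $N$ such that $\partial_v(\chi\cup\alpha)=0$ for every
symbol $\alpha$ with an entry in $1+\fm_v^N$. Indeed, over the henselization,
such an entry is a norm from the cyclic extension defined by $\chi$.
\item[(K5)] For $j=1$, the $\partial_v$ are the local invariants on the Brauer
group of a global field. Together with the archimedean invariants they sum to
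zero.
\end{enumerate}

We define $\chi_P$ by \eqref{eqn:symbol}. Admissibility and splitting at
infinity are defined as in the introduction, with $U$ in place of $X_\reg$. For
a parameter curve $C$, a point $x\in C\cap Y$ and $u\in\sO_{C,x}^\times$, put
\[
(\chi,u)_{C,x}=\sum m_i\,\partial_x(\chi|_{C_i}\cup\{u\}),
\]
where the sum is over the components through $x$. This depends only on the germ
of $C$ at $x$. If $\chi$ splits at infinity, (K2) and (K5) give
\begin{equation}\label{eqn:Artin}
\chi(\theta(\dv_C f))=\pm\sum_{x\in C\cap Y}(\chi,f)_{C,x}
\qquad(f\in\sO^\times_{C,Y}).
\end{equation}

\begin{lem}\label{lem:key}
Let $x\in Y$ be a closed point. Let $g_1,\dots,g_n\in\sO_{X,x}$ define a
one-dimensional germ $C$ with $C\cap Y=\{x\}$, and let $u\in\sO_{X,x}^\times$.
Then
\[
(\chi,u)_{C,x}=\pm\sum_P\chi_P\{u,g_1,\dots,g_n\},
\]
where $P$ runs through the flags with $x_0=x$ and
$x_{n-i}\in Y\cap V(g_1,\dots,g_i)$ for $0\le i\le n$. For each such flag, all
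the $g_i$ are units at $x_n$.
\end{lem}
\begin{proof}
We work on $\Spec\sO_{X,x}$. By Krull's theorem, the inequalities
\eqref{eqn:proper} hold there. They imply the last assertion. Put
$W_i=V(g_1,\dots,g_i)$ and
\[
\alpha_i=\sum_w m_w\,\chi|_w\cup\{u,g_{i+1},\dots,g_n\},
\]
where $w$ runs through the generic points of $W_i$, with multiplicities $m_w$.
These points lie in $U$. Let $\beta_i$ be the part of $\partial\alpha_i$
supported on $Y$. For $i<n$, (K2) gives
\[
\partial\alpha_i=\beta_i\pm\alpha_{i+1}+\gamma_i,
\]
where $\gamma_i$ is supported on the union of the $W_i\cap V(g_j)$ with
$j>i+1$.

Let $z\in Y\cap W_{i+1}$ be a point of dimension $n-i-1$. By
\eqref{eqn:proper}, it lies on no $V(g_j)$ with $j>i+1$. Hence
$\partial_z\gamma_i=0$. The equation $\partial_z\partial\alpha_i=0$ now says
that the component of $\beta_{i+1}$ at $z$ is $\pm\partial_z\beta_i$, with a
sign independent of $z$. Since $\beta_n=(\chi,u)_{C,x}$, the formula follows by
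iteration.
\end{proof}

\subsection{Reciprocity laws and differential forms}
Let $D$ be an integral projective scheme of dimension $n\ge1$ over $\F_p$, with
function field $F$. By a flag on $D$ we mean a flag $P=(x_0,\dots,x_n)$ ending
at its generic point. For a coherent sheaf $\sM$ with generic stalk $M$, the
boundary maps of Zariski cohomology with supports give a natural map
\[
c_P\colon M\to H^1_{x_{n-1}}(\sM)\to\cdots\to H^n_{x_0}(\sM)\to H^n(D,\sM).
\]
Applying this to the dualizing sheaf $\omega_D$ and composing with the trace,
we get $\Res_P\colon\Omega^n_F\to\F_p$.

A regular system of parameters $z=(z_1,\dots,z_n)$ at a regular closed point
$x$ defines a flag $P(z)$, formed by the generic points of the
$V(z_1,\dots,z_i)$. For $t\in\sO_{D,x}$, the residue theorem \cite{Lip} gives
\begin{equation}\label{eqn:res}
\Res_{P(z)}\Bigl(t\,\frac{dz_1\wedge\dots\wedge dz_n}{z_1\cdots z_n}\Bigr)
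=\pm{\rm Tr}_{k(x)/\F_p}(t(x)).
\end{equation}

The presentation of top cohomology used in the next proof is the Zariski form
of the one in \cite[\S1]{KS2}.

\begin{lem}\label{lem:dual}
Let $\sM$ be a torsion-free coherent sheaf on $D$. Suppose given additive maps
$\varphi_P\colon M\to\F_p$, indexed by the flags on $D$, such that:
\begin{enumerate}
\item $\varphi_P$ kills $\sM_{x_{n-1}}$;
\item for $a\in M$ and $0\le i<n$, if $x_i$ varies and the other points of $P$
are fixed, then almost all $\varphi_P(a)$ vanish and their sum is zero.
\end{enumerate}
Then there is a unique $F$-linear map $\lambda\colon M\to\Omega^n_F$ such that
$\varphi_P=\Res_P\circ\lambda$ for all $P$.
\end{lem}
\begin{proof}
For $x$ of codimension $j$, put $h(x)=H^j_x(\sM)$. Cohomology with support in
$x$ vanishes in degrees above $j$. So the coniveau spectral sequence shows that
$H^n(D,\sM)$ is the cokernel of
\[
\bigoplus_{\dim\ov{\{y\}}=1}h(y)\to\bigoplus_{x\text{ closed}}h(x).
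\]
The same argument on the punctured spectrum at a point $x$ of codimension
$j\ge2$ presents $h(x)$ as the cokernel of $\bigoplus h(z)\to\bigoplus h(y)$.
Here $z$ and $y$ run through the generizations of $x$ of codimension $j-2$ and
$j-1$. For $j=1$ we have $h(x)=M/\sM_x$.

By induction, $H^n(D,\sM)$ is the quotient of $\bigoplus_PM$ by the relations
expressed in (1) and (2). So the $\varphi_P$ come from a linear form on
$H^n(D,\sM)$. By Serre duality, this is induced by a map $\sM\to\omega_D$. We
let $\lambda$ be its generic stalk. Uniqueness follows from \eqref{eqn:res}.
\end{proof}

\subsection{A purity theorem}
We can now test admissibility on transversal curves at general points.

\begin{thm}\label{thm:purity}
Let $\xi\in Y$ have codimension one in $X$, and let $D$ be its reduced closure
in $\ov X$. Let $D^\circ\subset D_\reg\cap X$ be a dense open subset. Then
$\chi$ is admissible at $\xi$ if and only if
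\begin{equation}\label{eqn:test}
\chi_{P(g)}\{u,g_1,\dots,g_n\}=0
\end{equation}
for every closed point $x\in D^\circ$, every $u\in\sO_{X,x}^\times$, and all
$g_1,\dots,g_n\in\sO_{X,x}$ which induce a regular system of parameters on $D$.

If $m$ is invertible in $F=k(\xi)$, these conditions are equivalent to the
vanishing of
\[
\zeta=\sum_{v}\Cor_{k(v)/F}\partial_v(\chi)\in H^0(F,\Z/m(-1)),
\]
where $v$ runs through the branches of $X$ at $\xi$.
\end{thm}
\begin{proof}
Admissibility clearly implies \eqref{eqn:test}. For the rest, we may assume
that $m$ is a prime power. We discard the components of $\ov X$ which do not
contain $\xi$. Write $(R,\fm)$ for the local ring $\sO_{X,\xi}$.

Suppose first that $m$ is invertible in $F$. By (K3) and the projection
formula,
\[
\partial_\xi(\chi\cup\{u_1,\dots,u_d\})=\pm\zeta\cup\{\bar u_1,\dots,\bar u_d\}
\qquad(u_i\in R^\times).
\]
So $\zeta=0$ implies admissibility. Assume \eqref{eqn:test}, and choose
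$x\in D^\circ$ where $m$ is invertible. Then $\zeta$ extends to a homomorphism
$\mu_m\to\Z/m$ over $\sO_{D,x}$. By \eqref{eqn:test}, it induces zero on
$H^1(k(x),-)$. This functor takes Frobenius coinvariants, and Frobenius acts
trivially on $\Z/m$. Hence $\zeta=0$.

Suppose now that $F$ has characteristic $p$, that $m$ is a power of $p$, and
that \eqref{eqn:test} holds. We prove the following by descending induction on
$j\ge1$, for all flags $P$ on $D$:
\begin{equation}\label{eqn:level}
\chi_P\{1+a,u_1,\dots,u_n\}=0\qquad(a\in\fm^j,\ u_i\in R^\times).
\end{equation}
This will suffice. Indeed, the case $j=1$ shows that on symbols of units,
$\chi_P$ factors through $K^M_d(F)$. This group is $p$-divisible, because
$K_d^M(F)/p$ embeds in $\Omega^d_F=0$ \cite[Theorem~2.1]{BK}.

For large $j$, \eqref{eqn:level} follows from (K4). Assume it for $j+1$ and put
$M=\fm^j/\fm^{j+1}$.

\smallskip
\emph{Step 1: the differential form.}
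Fix $u_1,\dots,u_n$. The left side of \eqref{eqn:level} defines additive maps
$\varphi_P\colon M\to\F_p$. They satisfy condition (2) of
Lemma~\ref{lem:dual}, by (K1) for $i>0$ and by (K5) for $i=0$.

Let $B$ be the finite set of codimension one points $y\ne\xi$ of $\ov X$ which
lie outside $U$, or at which some $u_i$ is not a unit. Put
$\sJ=\sI_D^j\prod_{y\in B}\sI_{\ov{\{y\}}}^N$, with $N$ large enough for (K4) at
all these points. Let $\sM$ be the image of $\sJ$ in the constant sheaf $M$ on
$D$.

Take $z\in D$ of codimension one in $D$, and $a\in\sJ_z$. Then $1+a$ is a unit
at $z$. Let $\beta=\chi\cup\{1+a,u_1,\dots,u_n\}$, and let $y\ne\xi$ be a
codimension one point of $\ov X$ specializing to $z$. We have
$\partial_y\beta=0$, by (K4) if $y\in B$ and by (K2) otherwise. So (K1) gives
$\partial_z\partial_\xi\beta=0$. This is condition (1) of Lemma~\ref{lem:dual}.

We obtain $\lambda(u_1,\dots,u_n)\in\Hom_F(M,\Omega^n_F)$ such that
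\[
\chi_P\{1+a,u_1,\dots,u_n\}=\Res_P\bigl(\lambda(u_1,\dots,u_n)(a)\bigr).
\]
By uniqueness, $\lambda$ takes products to sums in each variable, is
skew-symmetric, and respects the relation $\{u,u\}=\{u,-1\}$. We must show that
$\lambda=0$.

\smallskip
\emph{Step 2: principal units.}
Let $a\in\fm^j$, $b\in\fm$ and $t\in R^\times$. In the function field of a
component on which $a\ne0$, the Steinberg relation for $a(1-b)/(1-ab)$ reads
\[
\{1-a,1-b\}=\Bigl\{1-ab,\ -\frac{a(1-b)}{1-a}\Bigr\}.
\]
It follows that on every component
\[
\{1-ta,1-b\}-\{1-a,1-tb\}
=\Bigl\{1-tab,\ \frac{t(1-a)(1-b)}{(1-ta)(1-tb)}\Bigr\}.
\]
Here $tab\in\fm^{j+1}$ and the second entry is a unit of $R$. So the induction
hypothesis gives
\begin{equation}\label{eqn:scale}
\lambda(1+tb,u_2,\dots,u_n)=\bar t\,\lambda(1+b,u_2,\dots,u_n).
\end{equation}

\smallskip
\emph{Step 3: the other variables.}
Suppose that $\lambda\ne0$. Choose $r\le n$ maximal, and
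$b_1,\dots,b_r\in\fm$, such that
\[
\mu(u_{r+1},\dots,u_n)=\lambda(1+b_1,\dots,1+b_r,u_{r+1},\dots,u_n)
\]
is not identically zero. By maximality, $\mu$ is trivial on $1+\fm$ in each
variable. So it depends only on the $\bar u_i\in F^\times$.

Fix all variables but one, and write $\mu(u)$. If $u,1-u\in R^\times$ and
$a\in\fm^j$, the elements $u(1+(1-u)a)$ and $(1-u)(1-ua)$ have sum $1$. Hence
\[
\{1+(1-u)a,1-u\}-\{1-ua,u\}+\{1+(1-u)a,1-ua\}=0.
\]
Multiply by the fixed entries and apply $\chi_P$. The last term contributes
zero, since $\mu(1-ua)=0$. We get
\[
\bar u\,\mu(u)+(1-\bar u)\,\mu(1-u)=0.
\]
Also $\mu(-1)=0$: it is killed by $2$, and $-1=1$ in $F$ if $p=2$. These
relations say that $\bar u\mapsto\bar u\,\mu(u)$, extended by zero, is
additive. So it is a derivation of $F$.

Thus $\mu$ comes from an $F$-multilinear map on $\Omega^1_F$. That map is
alternating, by skew-symmetry and the relation $\{u,u\}=\{u,-1\}$. For a
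suitable $a\in\fm^j$ we therefore have a nonzero $F$-linear map
$\Lambda\colon\Omega^{n-r}_F\to\Omega^n_F$ with
\[
\mu(u_{r+1},\dots,u_n)(a)
=\Lambda(\dlog\bar u_{r+1}\wedge\dots\wedge\dlog\bar u_n).
\]

\smallskip
\emph{Step 4: a transversal curve detects $\Lambda$.}
Choose a closed point $x\in D^\circ$ such that $a,b_1,\dots,b_r\in\sO_{X,x}$
and $\Lambda$ maps $\Omega^{n-r}_{D,x}$ onto $\Omega^n_{D,x}$. Let
$z_1,\dots,z_n\in\sO_{X,x}$ lift a regular system of parameters of $D$. Order
them so that $\omega=\Lambda(d\bar z_{r+1}\wedge\dots\wedge d\bar z_n)$
generates $\Omega^n_{D,x}$. For $t\in\sO_{X,x}$, equation \eqref{eqn:scale}
gives
\[
\chi_{P(z)}\Bigl\{1+ta,\frac{z_1+b_1}{z_1},\dots,\frac{z_r+b_r}{z_r},
z_{r+1},\dots,z_n\Bigr\}
=\Res_{P(z)}\frac{\bar t\,\omega}{\bar z_1\cdots\bar z_n}.
\]
By \eqref{eqn:res}, the right side is nonzero for some $t$. The left side is a
signed sum of terms $\chi_{P(z)}\{1+ta,g_1,\dots,g_n\}$, where each $g_i$ is
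$z_i$ or $z_i+b_i$. Since $a$ and the $b_i$ vanish on $D$, the element $1+ta$
is a unit at $x$ and $P(g)=P(z)$. So every term vanishes by \eqref{eqn:test}.
This contradiction shows that $\lambda=0$ and completes the induction.
\end{proof}

\section{Class field theory for singular schemes}\label{sec:CFT}
We first identify the Galois characters which factor through the Chow group. We
then show that the Chow group has no other characters.

\begin{prop}\label{prop:rec}
Let $\chi\in H^1(U,\Q/\Z)$. Then $\chi\circ\theta$ kills $\sR_0(X,Y)$ if and
only if $\chi$ splits at infinity and is admissible at every point of $Y$ of
codimension one in $X$.
\end{prop}
\begin{proof}
The conditions are sufficient by \eqref{eqn:Artin} and Lemma~\ref{lem:key}.
Assume conversely that $\chi\circ\theta$ kills $\sR_0(X,Y)$.

Let $C\subset X$ be an integral curve not contained in $Y$, and let $w$ be a
place of $k(C)$ with no center on $X$. By weak approximation, choose $f$ close
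to a given element of $k(C)_w^\times$, and close to $1$ at the other places
which have no center on $U$. By Corollary~\ref{cor:ray},
$\chi(\theta(\dv_Cf))=0$. By Artin reciprocity, the local component of $\chi$
at $w$ kills the given element. So $\chi$ splits at infinity.

Let $\xi$ and $D$ be as in Theorem~\ref{thm:purity}. Choose $D^\circ$ so small
that near each of its points, $Y$ equals $D$ and is set-theoretically defined
by one equation. Let $x$, $u$ and $g$ be as in \eqref{eqn:test}. The germ
$V(g)$ meets $Y$ only at $x$, so it has dimension one. By
Lemma~\ref{lem:ci}(1), applied to its schematic closure, it is the germ of a
parameter curve $C$.

Choose $f\in\sO^\times_{C,Y}$ congruent to $u$ to high order at $x$, and to $1$
to high order at the other points of $C\cap Y$. By Proposition~\ref{prop:move},
\eqref{eqn:Artin} and (K4), we have $(\chi,u)_{C,x}=0$. The only flag in
Lemma~\ref{lem:key} is $P(g)$, so \eqref{eqn:test} holds. By
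Theorem~\ref{thm:purity}, $\chi$ is admissible at $\xi$.
\end{proof}

\subsection{The existence theorems}
We recall three results about a regular connected quasi-projective scheme $W$
over $\Z$. Say that a subgroup $R\subset\sZ_0(W)$ \emph{has a modulus on every
curve} if for each integral curve $C\subset W$, it contains $\dv_C(f)$ for all
$f$ sufficiently close to $1$ at the non-archimedean places with no center on
$W$.
\begin{enumerate}
\item[(E1)] Let $W$ be flat over $\Z$ and let $R$ have a modulus on every
curve. Then $\sZ_0(W)/R$ is finite, and each of its characters is
$\chi\circ\theta$ for some $\chi\in H^1(W,\Q/\Z)$. This is Wiesend's existence
theorem \cite{Wie}, \cite{KeSc}: the hypothesis makes $\sZ_0(W)/R$ a discrete
quotient of his class group.
\item[(E2)] Let $W$ be the complement of an effective Cartier divisor $D$ in a
normal projective variety $\ov W$ over $\F_p$. Let $\CH_0(\ov W|D)$ be the
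quotient of $\sZ_0(W)$ by the cycles $\dv_C(f)$ with $f\equiv1\pmod{\nu^*D}$,
for all integral curves $C\not\subset|D|$ with normalization $\nu$. Then its
degree zero part is finite, and each of its characters of finite order is
$\chi\circ\theta$ for some $\chi\in H^1(W,\Q/\Z)$. The finiteness is due to
Deligne (see \cite{EK}). The second assertion is due to Kerz and Saito
\cite{KeS} for $p\ne2$, and to Binda, Krishna and Saito \cite{BKS} for all $p$.
\item[(E3)] Let $W$ be over $\F_p$, and let $\psi$ be a character of $\sZ_0(W)$
of finite order whose kernel has a modulus on every curve. If $\psi$ has the
form $\chi\circ\theta$ on a dense open subset, then it has this form on $W$.
This is the rank one case of \cite[Proposition~2.14]{Dr}, combined with class
field theory for curves.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:main}}
Take $Y=X_\sing$. We claim that $\CH_0(X)$ is finitely generated, and that
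every $\psi\colon\CH_0(X)\to\Q/\Z$ has the form $\chi\circ\theta$ with
$\chi\in H^1(U,\Q/\Z)$. By Corollary~\ref{cor:ray}, $\sR_0(X,Y)$ has a modulus
on every curve. If $X$ is flat over $\Z$, we apply (E1) to each component of
$U$. This proves the claim and shows that $\CH_0(X)$ is finite.

Let $X$ be over $\F_p$. Put $\ov Y=\ov X\setminus U$. A Cartier curve for
$(\ov X,\ov Y)$ restricts to one for $(X,Y)$, so
$\sR_0(\ov X,\ov Y)\subset\sR_0(X,Y)$. Choose $D$ for $(\ov X,\ov Y)$ by
Corollary~\ref{cor:modulus}. Let $X_1,\dots,X_r$ be the components of the
normalization of $\ov X$, and let $D_i$ be the pull-back of $D$ to $X_i$. We
obtain a homomorphism
\begin{equation}\label{eqn:surj}
\bigoplus_{i=1}^r\CH_0(X_i|D_i)\to\CH_0(X),
\end{equation}
which is surjective by Corollary~\ref{cor:ray}. By (E2), $\CH_0(X)$ is finitely
generated. So $\psi$ has finite order, and by (E2) again it is a Galois
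character on $\ov X\setminus|D|$. By (E3) it is a Galois character on $U$. This
proves the claim.

The character $\chi$ is unique, because $\theta$ has dense image. By
Proposition~\ref{prop:rec}, the map $\chi\mapsto\chi\circ\theta$ is therefore an
isomorphism from the group of ring class characters onto
$\Hom(\CH_0(X),\Q/\Z)$. A finitely generated abelian group embeds in its
profinite completion, so Pontryagin duality gives (1).

Suppose that $X$ is projective over $\F_p$. The degrees on the components
define a map $\CH_0(X)\to\Z^r$. Its kernel $A_0(X)$ is finite by
\eqref{eqn:surj} and (E2). Profinite completion is exact on finitely generated
abelian groups. So $A_0(X)$ maps isomorphically onto the kernel
$\pi_1^\rc(X)^0$ of $\pi_1^\rc(X)\to\wh\Z^r$. This is (2).

It remains to prove (3) over $\F_p$. Each component of $X$ contains an integral
curve $C$ which meets $\ov X\setminus|D|$ and is not proper. Choose
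$f\in k(C)^\times$ with a simple zero at one place having no center on $X$, and
close to $1$ at the other places over $|D|$. Then $\dv_C(f)$ is supported off
$|D|$ and has nonzero degree. It vanishes in $\CH_0(X)$ by
Corollary~\ref{cor:ray}. So each summand of \eqref{eqn:surj} has finite image.
\qed

\subsection{Proof of Corollary~\ref{cor:codim}}
Let $X$ and $X'$ be the two varieties and let $W$ be their common open subset.
By Zariski--Nagata purity, $X_\reg$, $W_\reg$ and $X'_\reg$ have the same
characters. Triviality at real points can be tested on $W_\reg$, whose real
points are dense in both regular loci. Admissibility can be tested on $W$ by
Theorem~\ref{thm:purity}. Thus $\pi_1^\rc(X)=\pi_1^\rc(X')$. By
Theorem~\ref{thm:main} and Corollary~\ref{cor:ray}, both Chow groups are
isomorphic to the image of $\sZ_0(W_\reg)$ in this group.
\qed

\section{Class field theory for open varieties}\label{sec:compact}
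In this section we prove Theorem~\ref{thm:compact}. The compactification is an
analogue of the order $\Z+\ff$ in a number field, with a projective space in
the role of $\Spec\Z$.

Let $U$ be a regular connected arithmetic variety. Choose a normal projective
compactification $X_0$ whose boundary $B=X_0\setminus U$ is the support of a
Cartier divisor. Put $\P=\P^l_\Z$ with $l=d-1$ in the flat case, and
$\P=\P^l_{\F_p}$ with $l=d$ otherwise. Let $k_0$ be the prime field of $k(U)$.
Let $\varphi_m\colon\P\to\P$ raise the homogeneous coordinates to the $m$-th
power.

\begin{lem}\label{lem:transfer}
There is a finite surjective morphism $\pi_0\colon X_0\to\P$ with
$\pi_0^{-1}(\A^l_{k_0})\subset U$. For every $m\ge1$, the corestriction of
function fields along $\varphi_m\circ\pi_0$ kills $H^1(U,\Z/m)$.
\end{lem}
\begin{proof}
Let $B'$ be the closure of $B_{k_0}$. We need forms $s_0,\dots,s_l$ with no
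common zero, such that $s_0$ vanishes on $B'$. Suitable powers of them then
define $\pi_0$. Over $\F_p$, choose them successively so that each lowers the
dimension of the common zero locus.

Over $\Z$, we use \cite[Theorem~5.1]{GLL}. It says that if a closed subscheme
of a projective $\Z$-scheme contains no positive-dimensional component of a
fiber, then some form vanishes on it and on no such component. This gives $s_0$
vanishing on $B'$, and then $s_1,\dots,s_{l-1}$, with common zero locus finite
over $\Z$. That locus has torsion Picard group, so some form $s_l$ has no zero
on it.

Let $\chi\in H^1(U,\Z/m)$ and $\chi_0=\Cor_{\pi_0}\chi$. We may assume that the
order of $\chi$ is a prime power. If it is invertible in $k_0$, then $\chi_0$
has zero residue along every prime divisor of $\A^l_{k_0}$. So $\chi_0$ comes
from $k_0$. Thus $\chi_0=\varphi_m^*\chi_0$, and
$\Cor_{\varphi_m}\chi_0=m^l\chi_0=0$ because $l\ge1$.

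If the order is a power of $p={\rm char}(k_0)$, it divides the inseparable
degree of $\varphi_m$. Corestriction of characters along a purely inseparable
extension is multiplication by the degree. So again
$\Cor_{\varphi_m}\chi_0=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:compact}}
Choose $m\ge2$ killing $\Gal(U'/U)$ and put $\pi=\varphi_m\circ\pi_0$. Let $\sI$
be the $N$-th power of the ideal of $B$, where $N\ge2$ is large enough for (K4)
to hold for all characters of $\Gal(U'/U)$ at all generic points of $B$. Define
\[
X=\Spec_{\P}(\sO_\P+\pi_*\sI),\qquad
\sO_\P+\pi_*\sI\subset\pi_*\sO_{X_0}.
\]
This scheme is integral and finite over $\P$, hence projective. The ideal
$\pi_*\sI$ defines a closed subscheme $Y\subset X$ which embeds in $\P$. The
normalization $X_0\to X$ identifies $U$ with $X\setminus Y$.

Let $\xi$ be a generic point of $Y$, with image $\xi'\in\P$. If $\sO_{X,\xi}$
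were regular, it would equal $\sO_{X_0,v}$ for a generic point $v$ of $B$. Then
$\sO_{\P,\xi'}$ would surject onto $\sO_{X_0,v}/\fm_v^2$. But $\pi_0(v)$ is the
generic point of the hyperplane at infinity or of a closed fiber of $\P^l_\Z$.
In the first case $\varphi_m$ has ramification index $m$ there, and in the
second it has residue degree $m^l$. Both are impossible, so $X_\reg=U$.

Let $\chi$ be a character of $\Gal(U'/U)$. Every unit of $\sO_{X,\xi}$ is the
product of a unit of $\sO_{\P,\xi'}$ and an element of $1+\sI_\xi$. By (K4), it
is therefore enough to test admissibility on symbols $\pi^*\alpha$, where
$\alpha$ is a symbol of units of $\sO_{\P,\xi'}$. The other points of $X$ over
$\xi'$ lie in $U$, and $\chi\cup\pi^*\alpha$ has zero residue there by (K2).
Since $k(\xi)=k(\xi')$, (K1) and Lemma~\ref{lem:transfer} give
\[
\partial_\xi(\chi\cup\pi^*\alpha)
=\partial_{\xi'}(\Cor_\pi(\chi)\cup\alpha)=0.
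\]
Thus $\chi$ is a ring class character of $X$. The first assertion follows from
Theorem~\ref{thm:main}.

By the same theorem, the ring class characters of any integral projective
compactification are generated by finitely many characters, together with the
constant characters in characteristic $p$. The constant characters are ring
class characters of every such compactification. By the first assertion, the
groups of ring class characters therefore form a directed family. Their union
is the group of all characters of $\pi_1^\ab(U)$ which are trivial at the real
points. Dualizing gives the second assertion.
\qed

\end{document}
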